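\documentclass[11pt, reqno]{amsart}
\usepackage[hmargin=32mm,vmargin=32mm]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\Hk}{\mathcal{H}_k}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\ta}{\mathsf{a}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
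\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Generating series on Shimura varieties of type $D$]{Generating series of Heegner cycles on Shimura varieties of type $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Heegner cycles to the Shimura varieties with a real factor $\SO^*(2n)$ that come from skew-hermitian spaces over a quaternion algebra. We prove that their cohomology classes, modulo invariant forms, are the coefficients of a holomorphic Hilbert cusp form of weight $n-\frac12$.
\end{abstract}

\maketitle

\section{\bf Introduction}

The curves of Hirzebruch and Zagier \cite{HZ} on a Hilbert modular surface gave the first modular generating series of algebraic cycles. Gross, Kohnen and Zagier \cite{GKZ} then related Heegner divisors on modular curves, corrected to have degree zero, to the coefficients of cusp forms of weight $3/2$. Borcherds \cite{Bo} placed both results in the setting of divisors on orthogonal Shimura varieties.

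In cohomology, Kudla and Millson proved modularity in every codimension for orthogonal and unitary groups (\cite{KM2}, \cite{Ku2}). Orthogonal groups with several indefinite places were studied by Rosu and Yott \cite{RY} and by Kudla \cite{Ku3}, and the symplectic group by Garc\'ia, Greer and Iribar L\'opez \cite{GGI}; see \cite{GT} for a survey. One family of classical hermitian domains is missing from this list, that of $\SO^*(2n)$. For compact quotients with one non-compact place, Shi \cite{Sh} found the classes of its special cycles among the Fourier coefficients of a non-holomorphic theta series. As far as we know, no holomorphic generating series has been constructed for this family.

We construct one here, over any totally real field and with any number of non-compact places. The quotient need not be compact. The result covers varieties of mixed type $D$, which are not of abelian type.

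The method of Kudla and Millson does not give such a series by itself. The dual partner of $\SO^*(2n)$ is $\Sp(1,1)$, whose symmetric space is real hyperbolic $4$-space and has no invariant complex structure. Its Fourier coefficients are indexed by an anisotropic ternary space, so there is no Fourier--Jacobi expansion either.

\bigskip

Here is the setting. Let $F$ be a totally real field with ring of adeles $\A$, and let $B$ be a quaternion algebra over $F$, with reduced norm $N$ and space of pure quaternions $B_0$. We assume that the set $\Sigma$ of real places where $B$ ramifies is {\it not empty}. Let $V$ be a right $B$-module of rank $n\geq 3$ with a nondegenerate skew-hermitian form:
\[
\ip{xa}{yb}=\bar a\ip{x}{y}b,\qquad \ip{y}{x}=-\overline{\ip{x}{y}}.
\]
The group $G=\SU(V)$ is a form of $\SO_{2n}$. For $v\in\Sigma$ we have $G(F_v)=\SO^*(2n)$, with hermitian symmetric domain
\[
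D_v=\{J\in G(F_v): J^2=-1,\ \ip{x}{Jx}>0 \text{ for } x\neq 0\}.
\]
For a real place $v\notin\Sigma$ we fix $B_v\simeq M_2(\R)$. Then $V_v=(V_v^\natural)^2$ for a real quadratic space $V_v^\natural$, and $\ip{x}{y}=\varepsilon\cdot((x_i,y_j))_{i,j}$ with $\varepsilon=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. We assume that $V_v^\natural$ has signature $(2n-2,2)$ at $e\geq0$ of these places, where $D_v$ is the space of oriented negative planes, and signature $(2n,0)$ at the others, where $D_v$ is a point. For $D=\prod_v D_v$ and a neat open compact subgroup $K\subset G(\A_f)$, the quotient
\[
M_K=G(F)\backslash D\times G(\A_f)/K
\]
is a finite union of connected Shimura varieties. If $F=\Q$, it parametrizes abelian varieties of dimension $2n$ with multiplication by a definite quaternion algebra. If $e>0$ and $n\geq5$, it is not of abelian type \cite{De}.

We call $T\in B_0$ {\it positive} if $T\neq0$ and $\varepsilon^{-1}T$ is positive definite at every real $v\notin\Sigma$. If $\ip{x}{x}$ is positive, let $D_x\subset D$ be defined by the conditions that $J$ preserves $xB_v$ for $v\in\Sigma$, and that the negative plane is orthogonal to $x_1,x_2$ at the $e$ other indefinite places. Its codimension is
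\[
c=(n-1)|\Sigma|+2e.
\]
For $T$ positive and $\phi\in\SSS(V(\A_f))^K$, let $Z(T,\phi)$ be the cycle on $M_K$ whose pullback to $D\times hK$ is the locally finite sum $\sum_{\ip{x}{x}=T}\phi(h^{-1}x)D_x$.

Now let $\TT\in B_0(\A_f)$ be such that $m=N(\TT)$ is a totally positive element of $F$. By Lemma \ref{choice} we can write
\begin{equation}\label{Ttb}
\TT=b^{-1}Tb,\qquad T\in B_0,\quad b\in B^\times(\A_f),\quad N(b)=t^{-1}\in F^\times,\quad tT \text{ positive}.
\end{equation}
Let $E^1$ be the norm one torus of the CM field $E=F(T)\simeq F(\sqrt{-m})$, and put $\phi^b(x)=\phi(xb)$. We define the {\it Heegner cycle}
\[
Y(\TT,\phi)=\int_{E^1(F)\backslash E^1(\A_f)}Z(tT,\phi^{ub})\,du.
\]
The measure has mass one, so this is a finite average over a class group of $E$. For $F=\Q$ the cycle is supported on abelian varieties that contain, up to isogeny, the square of an elliptic curve with complex multiplication by $E$.

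As in \cite{GKZ}, we remove the part of the class that comes from the degree. Let $\overline H{}^{2c}(M_K)$ be the quotient of $H^{2c}(M_K,\C)$ by the classes of the $G(F_\infty)$-invariant forms on $D$. Fix any $\OO_F$-lattice $L\subset B_0$, with closure $\widehat L$ in $B_0(\A_f)$. We call $\TT\in\widehat L$ {\it primitive} if it lies in $\p\widehat L$ for no prime $\p$. Our main result is:

\begin{thm}\label{main}
For every $\phi\in\SSS(V(\A_f))^K$ there is a nonzero ideal $\mathfrak n\subset\OO_F$ such that the following holds for each $\mu\in L/\mathfrak nL$.
\begin{enumerate}[(i)]
\item Let $\TT\equiv\mu$ be primitive, of totally positive norm $m\in F$. The class of $Y(\TT,\phi)$ in $\overline H{}^{2c}(M_K)$ depends only on $m$ and $\mu$, and not on $\TT$ or on the choices in (\ref{Ttb}).
\item Denote this class by $Y(m,\mu)$, and put $Y(m,\mu)=0$ if there is no such $\TT$. Then
\[
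Y_\mu(\tau)=\sum_{m\gg0}Y(m,\mu)\,e^{2\pi i\tr(m\tau)}
\]
is a holomorphic Hilbert cusp form of parallel weight $n-\frac12$ with values in $\overline H{}^{2c}(M_K)$.
\end{enumerate}
\end{thm}

The last assertion means that each linear functional on $\overline H{}^{2c}(M_K)$ takes $Y_\mu$ to a convergent series which is a cusp form for a congruence subgroup of $\SL_2(F)$. In Proposition \ref{nonzero} we give, for every $n\geq 3$, examples where $Y_\mu\neq0$. We do not compute the components of the classes along the invariant forms, and we make no claim about Chow groups.

\bigskip

The proof passes through two theta correspondences. For $v\in\Sigma$ we write down a closed Schwartz form of type $(n-1,n-1)$ on $D_v$. It is built from Anderson's holomorphic forms \cite{An}, as in \cite{Sh}, and we prove directly what we need about it. We use the Kudla--Millson form at the other places, and take the wedge product over all places as in \cite{RY} and \cite{Ku3}. The resulting theta series gives a cusp form $\Theta$ on $\Spin(U)$, where $U$ is the sum of $B_0$ and a hyperbolic plane. The Heegner cycles appear in the averages of its Fourier coefficients over the tori $E^1$.

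The main step is to show that these averages only see theta lifts from $\Mp_2$. As in Piatetski-Shapiro's work on the Saito--Kurokawa lift (\cite{PS}; see also \cite{Gan}, \cite{JS}), any other constituent with a nonzero average would lift to a generic cuspidal representation of $\Mp_4$. We show that the $K$-type of $\Theta$ at one place of $\Sigma$ is so small that unitarity forces this lift to be holomorphic there, which is a contradiction. Theta lifts are recognized from their archimedean components in \cite{BMM} by means of Arthur's classification, but our argument does not need it.

\section{\bf Background}

We write $[H]=H(F)\backslash H(\A)$ and give such a quotient volume one when it is compact. We take the additive character $\psi$ of $F\backslash\A$ that equals $e^{2\pi ix}$ at the real places. For $\rho\in F_\infty^\times$ we put $\Nm\rho=\prod_v\rho_v$. Throughout,
\[
k=n-2,\qquad \kappa=n-\tfrac12 .
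\]

\subsection{Poincar\'e duality}
Every linear functional on $H^{2c}(M_K,\C)$ is given by a closed form $\alpha$ with compact support, and its value on the class of a cycle $Z$ is $\int_Z\alpha$. We need a version of the Thom lemma of Kudla and Millson \cite{KM1}. Let $\ip{x}{x}$ be positive. The stabilizer $G_x$ is semisimple, and $G_x(F_\infty)$ is transitive on $D_x$. The exponential map identifies the normal bundle of $D_x$ with $D$, and we give its fibres the complex orientation.

\begin{lem}\label{thom}
Let $\varphi$ be a closed $G_x(F_\infty)$-invariant $2c$-form on $D$, of size $O(e^{-R\,d(z,D_x)})$ for every $R$. Let $\Gamma_x\subset G_x(F)$ be a torsion-free arithmetic group. For every bounded closed form $\alpha$ of complementary degree on $\Gamma_x\backslash D$,
\[
\int_{\Gamma_x\backslash D}\varphi\wedge\alpha=\Big(\int_{\rm fibre}\varphi\Big)\int_{\Gamma_x\backslash D_x}\alpha .
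\]
\end{lem}

\pf{Proof} Let $p_s$, $0\leq s\leq1$, be multiplication by $s$ in the normal bundle. It does not increase lengths, because $D_x$ is totally geodesic and $D$ has nonpositive curvature. The homotopy formula therefore gives $\alpha=p_0^*\alpha+d\nu$ with $|\nu(z)|=O(d(z,D_x))$. The volume of $\Gamma_x\backslash D_x$ is finite and the volume form grows at most exponentially along the fibres. Hence $\varphi\wedge\nu$ and its differential are integrable, and $\int d(\varphi\wedge\nu)=0$ by Stokes' theorem for complete manifolds \cite{Ga}. Finally we integrate $\varphi\wedge p_0^*\alpha$ along the fibres. The fibre integral of $\varphi$ is constant by invariance. \qed

\subsection{The Weil representation}
Let $G'$ be the unitary group of the hyperbolic hermitian plane over $B$. It equals $\Sp(1,1)$ at the places of $\Sigma$ and $\Sp_4(\R)$ at the other real places. Since $B$ is a division algebra, $G'$ has $F$-rank one. Its standard parabolic subgroup consists of elements $\nn(\beta)\mm(b)$ with $\beta\in B_0$, $b\in B^\times$. The Weil representation $\omega$ of $G'(\A)$ on $\SSS(V(\A))$ commutes with the linear action of $G(\A)$ and satisfies (see \cite{Ku1})
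\begin{equation}\label{weil}
\omega(\nn(\beta))\phi(x)=\psi\big((\beta,\ip{x}{x})\big)\phi(x),\qquad
\omega(\mm(b))\phi=\chi_V(Nb)|Nb|^n\phi^b .
\end{equation}
Here $(y,y')=N(y+y')-N(y)-N(y')$, and $\chi_V$ is the quadratic character attached to the discriminant of $V$. It equals $\sgn^n$ at every real place.

Let $U=F\ell\oplus B_0\oplus F\ell'$, with the form $Q(s\ell+y+s'\ell')=N(y)+ss'$. Its signature is $(4,1)$ at the places of $\Sigma$ and $(2,3)$ at the other real places. We use the standard isomorphism $G'\simeq\Spin(U)$, under which $\nn(\beta)$ fixes $\ell$ and sends $y\in B_0$ to $y+(\beta,y)\ell$, while $\mm(b)$ acts as $\ta(Nb)\rr(b)$. Here $\ta(t)$ multiplies $\ell$ by $t$ and $\ell'$ by $t^{-1}$, and $\rr(b)$ is conjugation by $b$ on $B_0$. For an automorphic form $\Psi$ on $G'$ or on $\Or(U)$ we write
\[
\Psi_T(g)=\int_{[B_0]}\Psi(\nn(\beta)g)\,\psi(-(\beta,T))\,d\beta .
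\]

\subsection{The theta correspondence}\label{theta}
For $\Phi\in\SSS(U(\A)^r)$, $g\in\Or(U)(\A)$ and $h\in\Mp_{2r}(\A)$, let
\[
\theta(g,h,\Phi)=\sum_{y\in U^r}\omega(h)\Phi(g^{-1}y).
\]
For an irreducible cuspidal representation $\pi$ of $\Or(U)(\A)$, let $\theta_r(\pi)$ be the span of the functions $\int_{[\Or(U)]}\Psi(g)\theta(g,h,\Phi)\,dg$ with $\Psi\in\pi$.

At a real place we work in the Fock space of polynomials times a Gaussian. It is graded by the number of creation operators, and the {\it degree} of a $K$-type is the least degree in which it occurs. We will use the following results.

\begin{enumerate}[(T1)]
\item (\cite{Pr}) Consider a real dual pair with complexified Lie algebras $\mathfrak{so}_l$ and $\mathfrak{sp}_{2r}$, where $l\geq2r$. There is a surjection $\gamma:\mathcal U(\mathfrak{so}_l)^{\Or_l}\to\mathcal Z(\mathfrak{sp}_{2r})$ with $\omega(z)=\omega(\gamma z)$. On infinitesimal characters it induces $\lambda\mapsto(\lambda,\frac l2-r-1,\frac l2-r-2,\dots)$, where only nonnegative entries are added.

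\item (\cite{Ho}) If $\pi_v$, $\sigma_v$ are irreducible and $\pi_v\otimes\sigma_v$ is a quotient of the Fock space, then the least degree of a $K$-type is the same for $\pi_v$ and for $\sigma_v$.

\item (\cite{Ra}) The first nonzero term of the sequence $\theta_1(\pi),\theta_2(\pi),\dots$ is cuspidal.

\item (\cite{JS}, extending work of M\oe glin) If $\theta_r(\pi)$ is nonzero and cuspidal, then it is irreducible, and $\pi$ is the span of the functions
\begin{equation}\label{lift}
\vartheta(f,\Phi)(g)=\int_{[\Sp_{2r}]}f(h)\,\overline{\theta(g,h,\Phi)}\,dh,\qquad f\in\theta_r(\pi).
\end{equation}
\end{enumerate}

For $r=1$ the Fourier coefficients of (\ref{lift}) are computed as in \cite{PS}. Poisson summation along $\ell$ turns $\theta$ into a sum over $B_0\times F^2$, with $\SL_2$ acting linearly on $F^2$. The origin of $F^2$ contributes only to the constant term, and the other orbit unfolds the integral. Let $\mathcal N\subset\SL_2$ be the upper unipotent subgroup and $f_m$ the $m$th Fourier coefficient of $f$. For $T\neq0$ and $m=N(T)$ one gets
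\begin{equation}\label{coef}
\vartheta(f,\Phi)_T(g)=\int_{\mathcal N(\A)\backslash\SL_2(\A)}f_m(h)\int_{\A}\overline{\omega(h)\Phi(g^{-1}(s\ell+T))}\,\psi(s)\,ds\,dh .
\end{equation}

\subsection{Lowest weight modules}

\begin{lem}\label{lowest}
Let $\sigma$ be an irreducible unitary representation of $\Mp_4(\R)$ with infinitesimal character $(k+\frac12,\frac12)$. Suppose that it has a $K$-type of highest weight $(\frac32+p,\frac32+q)$ with $|p|+|q|\leq k$. Then $\sigma$ has no Whittaker model.
\end{lem}

\pf{Proof} Let $w$ be a unit vector in a $K$-type of highest weight $(a_1,a_2)$, and let $X_j$ be an orthonormal basis of the antiholomorphic tangent space $\p_-$. If $\lambda$ is the infinitesimal character, expanding the Casimir operator shows that $\sum\|X_jw\|^2$ is a positive multiple of $(a_1-1)^2+(a_2-2)^2-|\lambda|^2$ (see \cite{Pa}). In our case this number is
\[
p^2+q^2+p-q-k^2-k\leq0 .
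\]
So $\p_-$ annihilates the $K$-type.

A Whittaker function of $w$ transforms under the Siegel unipotent radical by the character of a symmetric matrix $S$ of rank one. The equations $\p_-w=0$ are the Cauchy--Riemann equations. They force the restriction of this function to $a\in\GL_2^+(\R)$ to be $e^{-2\pi\tr({}^t\!aSa)}$ times a matrix coefficient of a finite dimensional representation. It is thus polynomial along the unipotent subgroup of $\GL_2$ fixing $S$. But it also transforms under this subgroup by a nontrivial unitary character, so it vanishes. The lemma follows from the Iwasawa decomposition and irreducibility. \qed

\section{\bf Construction of the Schwartz forms and the theta series}

In this section we construct a cusp form on $G'$ whose Fourier coefficients contain the classes of the cycles $Z(T,\phi)$.

\subsection{The Heegner cycles}
We first check that $Y(\TT,\phi)$ is always defined.

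\begin{lem}\label{choice}
Every $\TT\in B_0(\A_f)$ of totally positive norm $m\in F$ can be written as in (\ref{Ttb}).
\end{lem}

\pf{Proof} By the Hasse--Minkowski theorem there is $T\in B_0$ of norm $m$. The elements $T$ and $\TT$ are conjugate at every finite place, and integrally so at almost all of them. So $\TT=b^{-1}Tb$, and we may multiply $b$ on the left by a finite idele of $E=F(T)$.

Complete $N(b)$ to an idele $a$ as follows. At a real $v\notin\Sigma$, choose $a_v=\pm1$ so that $a_v\varepsilon^{-1}T$ is positive definite. At the places of $\Sigma$, choose signs so that $a$ is in the kernel of the quadratic character of $E/F$. This is possible because $\Sigma\neq\emptyset$ and $E$ is a CM field. By class field theory $aN(u)=t^{-1}\in F^\times$ for some $u\in\A_E^\times$. The signs of $t$ are those of $a$, and $u_fb$ has the required properties. \qed

\subsection{The Schwartz form at a ramified place}\label{ramified}
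Fix $v\in\Sigma$. We identify $V_v$ with $\HH^n$, with the form $\ip{x}{y}=-\sum\bar x_r\,i\,y_r$. Left multiplication by $i$ is a point of $D_v$, with stabilizer $\Un(n)$. Write $x=\xi+\zeta j$ with $\xi,\zeta\in\C^n$. The tangent space of $D_v$ at this point consists of the matrices $X_A=Aj$, where $A$ is a complex skew-symmetric matrix, and
\begin{equation}\label{XA}
X_A\,x=-A\bar\zeta+A\bar\xi j .
\end{equation}
Let $\omega_{rs}=-\omega_{sr}$ be the linear form $X_A\mapsto A_{rs}$.

For commuting variables $u=(u_1,\dots,u_n)$, put $\nu_s(u)=\sum_ru_r\omega_{rs}$ and $\eta_r=(-1)^{r-1}\bigwedge_{s\neq r}\nu_s$. The relation $\sum u_s\nu_s=0$ gives $u_s\eta_r=u_r\eta_s$ and $\nu_1\wedge\dots\wedge\nu_n=0$. Hence $\eta_r=u_r\eta$ for an $(n-1)$-form $\eta(u)$ whose coefficients are homogeneous polynomials of degree $k$. It satisfies
\begin{equation}\label{eta}
\nu_s(u)\wedge\eta(u)=0\ \text{ for all } s,\qquad \eta(1,0,\dots,0)=\omega_{12}\wedge\dots\wedge\omega_{1n}.
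\end{equation}
Let $\bar\eta(u)$ be defined in the same way from the $\bar\omega_{rs}$. The creation operators
\[
a_r=\xi_r-\frac1\pi\frac{\partial}{\partial\bar\xi_r},\qquad \bar a_r=\bar\xi_r-\frac1\pi\frac{\partial}{\partial\xi_r}
\]
commute with each other, and we define
\[
\varphi_v=\eta(\bar a)\wedge\bar\eta(a)\,e^{-\pi|x|^2}.
\]

An element $g\in\Un(n)$ acts by $\xi\mapsto g\xi$ and $A\mapsto gA\,{}^t\!g$. It multiplies $\eta(\bar\xi)$ by $\det g$, so $\varphi_v$ is $\Un(n)$-invariant. It therefore extends to an element of $(\SSS(V_v)\otimes\Omega^{n-1,n-1}(D_v))^{G(F_v)}$.

The Gaussian is fixed by a maximal compact subgroup $K'_v\simeq\Sp(1)\times\Sp(1)$ of $G'(F_v)$, whose image in $\SO(U_v)$ is $\SO(4)$. Let $\Hk$ be the representation of $\Or(4)$ on harmonic polynomials of degree $k$. Its restriction to $K'_v$ is $\Sym^k\boxtimes\Sym^k$.

\begin{prop}\label{form}
The form $\varphi_v$ has the following properties.
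\begin{enumerate}[(1)]
\item It is closed.
\item It generates the representation $\Hk$ of $K'_v$.
\item The fibre integral of $\varphi_v(x)$ is nonzero for $x=(\lambda,0,\dots,0)$ with $\lambda>0$ large.
\end{enumerate}
\end{prop}

\pf{Proof} (1) By (\ref{XA}), the differential of the complex of invariant Schwartz forms is $d'+\overline{d'}$, where
\[
d'=\sum_{r,s}\omega_{rs}\wedge\Big(\bar\zeta_s\frac{\partial}{\partial\xi_r}+\bar\xi_r\frac{\partial}{\partial\zeta_s}\Big).
\]
The form $\varphi_v$ depends on $\zeta$ only through the Gaussian. Therefore
\[
d'\varphi_v=-\pi\sum_s\bar\zeta_s\,\nu_s(\bar a)\wedge\varphi_v,
\]
which is zero by (\ref{eta}). The conjugate computation gives $\overline{d'}\varphi_v=0$.

(2) Under $\Un(n)$, the space of all creation operators on $V_v$ is $(\C^n\otimes\C^2)\oplus(\overline{\C^n}\otimes\C^2)$. The $a_r$ span a subspace $\C^n\otimes w$ of the first summand, and the $\bar a_r$ a subspace $\overline{\C^n}\otimes w'$ of the second. The group $K'_v$ acts faithfully and commutes with $\Un(n)$, so it acts as $\SU(2)\times\SU(2)$ on the two spaces $\C^2$. As $\varphi_v$ has bidegree $(k,k)$ in $(a,\bar a)$, it transforms like $w^k\otimes w'^k$.

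(3) The normal space of $D_x$ consists of the $X_A$ with $A_{rs}=0$ for $r,s>1$. We use the coordinates $z=(A_{12},\dots,A_{1n})$. By (\ref{XA}), the vector $\exp(-X_A)x$ has $\xi=(\lambda\cosh|z|,0,\dots,0)$ and squared length $\lambda^2\cosh2|z|$. So the restriction of $\varphi_v(x)$ to the fibre is
\[
\Big(\sum_{l=0}^{k}\lambda^{2l}P_l(z)\Big)e^{-\pi\lambda^2\cosh2|z|}\,dz\,d\bar z,
\]
where the $P_l$ are smooth and of at most exponential growth. The top degree part of $\varphi_v$ is $4^k\eta(\bar\xi)\wedge\bar\eta(\xi)e^{-\pi|x|^2}$, so $P_k(0)\neq0$ by (\ref{eta}). By Laplace's method, the integral is asymptotic to a nonzero multiple of $\lambda^{-2}e^{-\pi\lambda^2}$. \qed

\subsection{The product over the real places}
At the $e$ indefinite places outside $\Sigma$, let $\varphi_v$ be the Kudla--Millson form of type $(2,2)$ on $(V_v^\natural)^2$. It is closed, invariant, even in $x$ and lies in the Fock space. Its fibre integral is a nonzero multiple of $e^{-\pi\sum(x_i,x_i)}$ when $x_1,x_2$ span a positive plane (\cite{KM2}, \cite{Ku2}). At the definite places, let $\varphi_v$ be the Gaussian. With $p_v:D\to D_v$ the projections, we put
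\[
\varphi=\bigwedge_vp_v^*\varphi_v\in(\SSS(V_\infty)\otimes\Omega^{c,c}(D))^{G(F_\infty)}.
\]

Let $x\in V_\infty$ be such that $T=\ip{x}{x}$ is positive at each place. Let $z_0\in D_x$, and let $X$ be normal to $D_x$ at $z_0$. At each place $X$ is $B_v$-linear, is symmetric for the majorant at $z_0$, and exchanges $xB_v$ with its orthogonal complement. Hence some unit vector $y\in xB_v$ has $|e^{-X}y|^2=\cosh 2\|X\|$, and so $|e^{-X}x|\gg e^{\|X\|}$. It follows that $\omega(g)\varphi(x)$ has the decay required in Lemma \ref{thom}, for all $g\in G'(F_\infty)$. We define
\[
W_T(g)=\int_{\rm fibre}\omega(g)\varphi(x).
\]
By Witt's theorem this depends on $x$ only through $T$. For $b\in B_\infty^\times$ of totally positive norm, (\ref{weil}) gives
\begin{equation}\label{Wm}
W_T(\mm(b)g)=\Nm(Nb)^n\,W_{\bar bTb}(g).
\end{equation}
These $b$ act transitively on the positive $T$. Since $W_T$ is a product of local fibre integrals, Proposition \ref{form}(3) allows us to fix a positive $T_0\in B_{0,\infty}$ and $g_0\in G'(F_\infty)$ with
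\begin{equation}\label{g0}
N(T_0)=1,\qquad W_{T_0}(g_0)\neq0 .
\end{equation}

\subsection{The theta series}
Let $\alpha$ be a closed form with compact support on $M_K$ that defines a linear functional on $\overline H{}^{2c}(M_K)$. For $g\in G'(\A)$ we put
\[
\Theta(g)=\int_{M_K}\Big(\sum_{x\in V}\omega(g_f)\phi(h^{-1}x)\,\omega(g_\infty)\varphi(x)\Big)\wedge\alpha ,
\]
where $h$ is the coordinate in $G(\A_f)/K$. The series converges normally on the support of $\alpha$. So $\Theta$ is a smooth function of moderate growth on $[G']$, and it is finite under a maximal compact subgroup.

\begin{prop}\label{Theta}
The function $\Theta$ is a cusp form with the following properties.
\begin{enumerate}[(a)]
\item At each real place it has infinitesimal character $(k+\frac12,\frac12)$ for $\mathfrak{so}_5$.
\item At each $v\in\Sigma$ it is of type $\Hk$ under $K'_v$.
\item For positive $T$ we have $\Theta_T(g)=W_T(g_\infty)\int_{Z(T,\,\omega(g_f)\phi)}\alpha$.
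\end{enumerate}
\end{prop}

\pf{Proof} By Wigner's lemma \cite[I.4.1]{BW}, the centre of $\mathcal U(\mathfrak{so}_{2n})$ acts on relative Lie algebra cohomology through the infinitesimal character $(n-1,\dots,0)$ of the trivial representation. An exact Schwartz form has an exact theta series, which pairs to zero with $\alpha$. So (T1) shows that $\Theta$ has infinitesimal character $(n-1,n-2)$ for $\mathfrak{sp}_4$. This is (a), and it shows that $\Theta$ is an automorphic form. Part (b) is Proposition \ref{form}(2).

The coefficient $\Theta_T$ is obtained by restricting the sum to $\ip{x}{x}=T$. For positive $T$ we write $M_K$ as a union of quotients $\Gamma\backslash D$, unfold each $\Gamma$-orbit of vectors $x$, and apply Lemma \ref{thom}. This gives (c).

In the constant term $\Theta_0$, the vector $x=0$ contributes an invariant form, which pairs to zero with $\alpha$. The remaining terms show that $\Theta_0(\mm(\lambda)g)$ decreases faster than every power of the real number $\lambda$ as $\lambda\to\infty$. But the constant term of an automorphic form is a finite linear combination of functions $\lambda^s(\log\lambda)^j$. Hence $\Theta_0=0$, and $\Theta$ is cuspidal because $G'$ has rank one. \qed

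\section{\bf Modularity of $Y_\mu(\tau)$}

Let $\dd(\rho)=\diag(\rho,\rho^{-1})\in\SL_2$. If $f$ is a holomorphic cusp form of parallel weight $\kappa$ on $\Mp_2(\A)$, then
\[
f_m(h)=w_m(h_\infty)\,a(m,h_f),
\]
where $w_m$ is the Whittaker function of weight $\kappa$ with $w_m(\dd(\rho))=\Nm(\rho)^\kappa e^{-2\pi\tr(m\rho^2)}$ for $\rho\gg0$. For each $h_f$, the numbers $a(m,h_f)$ are the coefficients of a classical Hilbert cusp form of weight $\kappa$.

The centre of $G'$ is $\mm(\mu_2)$, and $\mu_2$ lies in every torus $E^1$. So we can average $\phi$ over $\mu_2(\A_f)$ without changing the Heegner cycles. Each $\varphi_v$ is even, and we may therefore assume that $\Theta$ factors through the image $G^+$ of $G'(\A)$ in $\Or(U)(\A)$. We will deduce Theorem \ref{main} from:

\begin{prop}\label{key}
There is a finite sum $\Theta'=\sum_j\vartheta(f_j,\Phi_j)$, where the $f_j$ are holomorphic cusp forms of parallel weight $\kappa$ on $\Mp_2(\A)$, such that
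\[
\int_{[E^1]}\Theta_T(\mm(u)g)\,du=\Theta'_T(g)
\]
for all $g\in G'(\A)$ and all $T\in B_0$ of totally positive norm, with $E=F(T)$.
\end{prop}

We prove two lemmas about cusp forms on $\Or(U)$ in Section \ref{orth}, and then the proposition and the theorem.

\subsection{Cusp forms on $\Or(U)$}\label{orth}
The group $G^+$ is the common kernel of the determinant and the spinor norm. So
\[
\mathcal A=\Or(U)(\A)/\Or(U)(F)G^+
\]
is a compact abelian group of exponent two.

\begin{lem}\label{extend}
The form $\Theta$ is the restriction to $G^+$ of a cusp form on $\Or(U)(\A)$ that has the properties (a) and (b) of Proposition \ref{Theta}.
\end{lem}

\pf{Proof} Only finitely many classes in $F^\times/F^{\times2}$ have even valuation at all primes. So there is a finite set $S$ of primes such that none of the nontrivial ones is a square at all primes of $S$. Enlarging $S$, we choose an open compact subgroup $C=\prod C_\p$ of $\Or(U)(\A_f)$ with three properties: $C\cap G^+$ fixes $\Theta$; $C_\p\subset G^+$ for $\p\in S$; and $C_\p$ has unit spinor norms for $\p\notin S$.

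An element of $\Or(U)(F)\cap G^+C$ then has determinant one and trivial spinor norm, so it comes from $G'(F)$. Hence $\gamma g c'\mapsto\Theta(g)$ is a well defined function on the open subgroup $\Or(U)(F)G^+C$. We extend it by zero. The extension is cuspidal because $G^+$ contains the adelic points of all unipotent radicals, and it inherits (a) and (b). \qed

\medskip
The next lemma is the central point of the argument. Fix $v_0\in\Sigma$.

\begin{lem}\label{descend}
Let $\pi$ be an irreducible cuspidal representation of $\Or(U)(\A)$ such that $\pi_{v_0}$ has infinitesimal character $(k+\frac12,\frac12)$ and contains the $\SO(4)$-type $\Hk$. Suppose that $\int_{[E^1]}\Psi_T(\mm(u)g)\,du\neq0$ for some $\Psi\in\pi$, some $T\neq0$ and some $g$. Then $\theta_1(\pi\otimes\chi)\neq0$ for a character $\chi$ of $\mathcal A$.
\end{lem}

\pf{Proof} We proceed in three steps.

\medskip
{\bf Step 1:} We choose $\chi$. Let $H$ be the orthogonal group of the plane $T^\perp\subset B_0$. Its identity component is $\rr(E^\times)$, with spinor norm $N_{E/F}$, and $H(\A)\cap G^+$ is the image of $E^1(\A)$. The function $r\mapsto\int_{[E^1]}\Psi_T(\mm(u)rg)\,du$ is thus a nonzero continuous function on the compact abelian group
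\[
\mathcal A_H=H(\A)/H(F)(H(\A)\cap G^+).
\]
It has a nonzero integral against some character $\chi$ of $\mathcal A_H$.

By the Hasse norm theorem for $E/F$, the map $\mathcal A_H\to\mathcal A$ is injective. Let $\Or(4)\times\Or(1)$ be the maximal compact subgroup of $\Or(U_{v_0})$, and $\delta$ the generator of $\Or(1)$. We claim that $\delta\notin\mathcal A_H$. Its product with a reflection in $H(F_{v_0})$ has determinant one, and has as spinor norm the idele equal to $-1$ at $v_0$ and $1$ elsewhere. This idele is not in $F^\times N(\A_E^\times)$, because $E$ is complex at $v_0$.

We can therefore extend $\chi$ to $\mathcal A$ with either value at $\delta$. We choose the value so that $\pi'=\pi\otimes\chi$ contains at $v_0$ a type $(\Hk\otimes\det^\epsilon)\boxtimes1$ of $\Or(4)\times\Or(1)$, for some $\epsilon\in\{0,1\}$. By construction there is $\Psi'\in\pi'$ for which
\[
\mathcal B(g)=\int_{[H]}\Psi'_T(rg)\,dr
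\]
is not identically zero.

\medskip
{\bf Step 2:} We show that $\theta_2(\pi')$ is generic, by the computation of \cite{Fu}. Take the Fourier coefficient of the lift of $\Psi'$ along the Siegel unipotent radical that selects the pairs $(y_1,y_2)\in U^2$ with
\[
Q(y_1)=0,\qquad (y_1,y_2)=0,\qquad Q(y_2)=N(T).
\]
Integrate it against $\psi(-s)$ over the substitutions $(y_1,y_2)\mapsto(y_1,y_2+sy_1)$, $s\in F\backslash\A$. The result is a Whittaker coefficient.

The pairs with $y_1=0$ do not contribute. The others form the $\Or(U)(F)$-orbit of $(\ell,T)$, whose stabilizer is $R=H\ltimes\nn(T^\perp)$. Since $\nn(\beta)(\ell,T)=(\ell,T+(\beta,T)\ell)$, the Whittaker coefficient at the identity unfolds to
\[
\int_{R(\A)\backslash\Or(U)(\A)}\mathcal B(g)\,\Phi(g^{-1}\ell,g^{-1}T)\,dg .
\]
This converges absolutely because $\Psi'$ is rapidly decreasing. It is the integral of $\Phi$ against the image of the nonzero measure $\mathcal B(g)\,dg$ under a continuous injection into $U(\A)^2$. So it is nonzero for some $\Phi$.

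\medskip
{\bf Step 3:} Suppose that $\theta_1(\pi')=0$. Then $\theta_2(\pi')$ is cuspidal by (T3), and it has an irreducible generic summand $\sigma$. The representation $\sigma_{v_0}$ is unitary and has a Whittaker model, and $\pi'^\vee_{v_0}\otimes\sigma_{v_0}$ is a quotient of the Fock space. By (T1), $\sigma_{v_0}$ has infinitesimal character $(k+\frac12,\frac12)$.

As a representation of $\Or(4)\times\Or(1)$, the Fock space is the space of polynomials on $(\R^4)^2\oplus(\R^1)^2$. Evaluating at a point shows that every $\Or(4)$-type in it has a nonzero vector fixed by $\Or(2)$. The type $\Hk\otimes\det$ has none, since an $\SO(2)$-invariant polynomial on $\R^4$ is $\Or(2)$-invariant. Hence $\epsilon=0$, and $\pi'^\vee_{v_0}$ contains $\Hk\boxtimes1$, which occurs in degree $k$.

By (T2), $\sigma_{v_0}$ has a $K$-type of degree at most $k$. In signature $(4,1)$ the Gaussian has weight $(\frac32,\frac32)$, and each creation operator changes one coordinate by $\pm1$. So this $K$-type has highest weight $(\frac32+p,\frac32+q)$ with $|p|+|q|\leq k$. This contradicts Lemma \ref{lowest}. \qed

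\subsection{Proof of modularity}\

\pf{Proof of Proposition \ref{key}} We write the extension of Lemma \ref{extend} as a finite sum of forms $\Psi$, each lying in an irreducible cuspidal representation $\pi$ and satisfying (a) and (b). We discard those for which all the averages over the tori $E^1$ vanish. Twisting by a character of $\mathcal A$ does not change the restriction to $G^+$. So by Lemma \ref{descend} we may assume that $\sigma=\theta_1(\pi)\neq0$ for each remaining $\pi$. By (T3) and (T4), $\sigma$ is irreducible and cuspidal, and $\Psi$ is a finite sum of lifts $\vartheta(f,\Phi)$ with $f\in\sigma$.

By (T1), each real component $\sigma_v$ has infinitesimal character $k+\frac12\geq\frac32$. Being unitary, it is a discrete series of lowest weight $\kappa$ or of highest weight $-\kappa$. If the second case occurs at some place, then $f_m=0$ for all $m\gg0$, and by (\ref{coef}) we can discard $\Psi$. Otherwise each $f$ is a sum of derivatives of holomorphic forms of weight $\kappa$. Integration by parts moves the derivatives onto $\Phi$.

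Let $\Theta'$ be the sum of the lifts that remain. By (\ref{coef}), $\Theta'_T$ is left invariant under $\mm(E^1(\A))$, so it equals its own average. \qed

\pf{Proof of Theorem \ref{main}} Let $\TT$ be primitive of norm $m\gg0$, and let $T,t,b$ be as in (\ref{Ttb}). Choose $b_\infty\in B_\infty^\times$ of totally positive norm with $\bar b_\infty(tT)b_\infty=T_0$, and define $\rho\in F_\infty^\times$ by $\rho^{-1}=tN(b_\infty)$. Then
\[
b_\infty^{-1}Tb_\infty=\rho T_0,\qquad \rho^2=m .
\]
We apply Proposition \ref{key} with the index $tT$, at the point $g=\mm(b_\infty)g_0\,\mm(b)$.

We begin with the left side. The element $\mm(b)$ contributes in (\ref{weil}) the factor $\chi_{V,f}(t)|t|_f^{-n}$, which equals $\Nm(t)^n$ because $\chi_V=\sgn^n$ at the real places. By (\ref{Wm}), $W_{tT}$ is left invariant under $\mm(E^1(F_\infty))$. So Proposition \ref{Theta}(c) and (\ref{Wm}) show that the left side is
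\begin{equation}\label{left}
\Nm(\rho)^{-n}\,W_{T_0}(g_0)\int_{Y(\TT,\phi)}\alpha .
\end{equation}

On the right side, consider one term $\vartheta=\vartheta(f,\Phi)$. We may assume that $\Phi=\Phi_\infty\otimes\Phi_f$ and that $\Phi_\infty$ has parallel weight $\kappa$, since the other weights do not contribute. Left invariance under $\ta(t)\in\Or(U)(F)$ gives $\vartheta_{tT}(g)=\vartheta_T(\ta(t)g)$. The infinite part of $\ta(t)g$ is $\ta(\rho^{-1})\rr(b_\infty)g_0$, and its finite part is $\rr(b)$. So (\ref{coef}) gives $\vartheta_{tT}(g)=I_\infty(\rho)\,I_f(\TT)$, where
\begin{align*}
I_\infty(\rho)&=\int_{\mathcal N(F_\infty)\backslash\SL_2(F_\infty)}w_{\rho^2}(h)\int_{F_\infty}\overline{\omega(h)\Phi_\infty(\rho\,g_0^{-1}(s\ell+T_0))}\,\psi(s)\,ds\,dh,\\
I_f(\TT)&=\int_{\mathcal N(\A_f)\backslash\SL_2(\A_f)}a(m,h)\int_{\A_f}\overline{\omega(h)\Phi_f(s\ell+\TT)}\,\psi(s)\,ds\,dh .
\end{align*}

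We claim that
\begin{equation}\label{arch}
I_\infty(\rho)=\Nm(\rho)^{-n}I_\infty(1).
\end{equation}
For $\rho\gg0$, the dilation by $\rho$ is the operator $\Nm(\rho)^{-5/2}\omega(\dd(\rho))$. The substitution $h\mapsto\dd(\rho)^{-1}h$ contributes $\Nm(\rho)^2$ from the measure, and $w_{\rho^2}(\dd(\rho)^{-1}h)=\Nm(\rho)^{-\kappa}w_1(h)$. The exponents add up to $-n$. It remains to consider the signs of $\rho$. The Gaussian on $U_v$ has weight $\frac32$ or $-\frac12$, and each creation operator changes the parity and moves the weight by $\pm1$. A function of weight $n-\frac12$ therefore has parity $(-1)^n$ at every real place. This proves (\ref{arch}).

Next we show that $I_f$ is a finite sum. Write $h=\dd(y)h'$, with $y\in\A_f^\times$ and $h'\in\SL_2(\widehat\OO_F)$. The inner integral is a multiple of
\[
\int_{\A_f}\overline{\omega(h')\Phi_f(s\ell+y\TT)}\,\psi(s/y)\,ds .
\]
This vanishes unless $y\TT$ and $y^{-1}$ lie in fixed compact subsets of $B_0(\A_f)$ and $\A_f$. As $\TT$ is primitive, $y$ is then confined to a compact subset of $\A_f^\times$ independent of $\TT$. The integrand of $I_f$ is right invariant under a fixed open subgroup. So there are finitely many $h_i$, and functions $\Xi_i\in\SSS(B_0(\A_f))$, such that $I_f(\TT)=\sum_ia(m,h_i)\,\Xi_i(\TT)$ for all primitive $\TT$.

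We now compare with (\ref{left}). The factor $\Nm(\rho)^{-n}$ cancels, and by (\ref{g0}) we obtain
\begin{equation}\label{final}
\int_{Y(\TT,\phi)}\alpha=\sum_i\Xi_i(\TT)\,a_i(m)
\end{equation}
for a finite collection of functions $\Xi_i\in\SSS(B_0(\A_f))$ and of cusp forms $\sum a_i(m)e^{2\pi i\tr(m\tau)}$ of weight $\kappa$. This collection depends only on $\phi$, $L$ and $\alpha$. Let $\alpha$ run through a basis of the dual of the finite dimensional space $\overline H{}^{2c}(M_K)$, and choose $\mathfrak n$ so that all the $\Xi_i$ are invariant under $\mathfrak n\widehat L$. This proves (i).

Let $\mathcal M\subset\A_f$ be the set of norms of the primitive $\TT\equiv\mu$. It is a product of local sets. These are open and compact, since $N$ is a submersion away from $0$, and they equal $\OO_{F,\p}$ for almost all $\p$. So $\mathcal M$ is open and compact. By (\ref{final}), the value of $\alpha$ on $Y_\mu(\tau)$ is
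\[
\sum_i\Xi_i(\mu)\sum_{m\in\mathcal M}a_i(m)\,e^{2\pi i\tr(m\tau)} .
\]
By finite Fourier inversion, each inner sum is a finite linear combination of translates $\tau\mapsto\tau+s$, $s\in F$, of a cusp form of weight $\kappa$. It is therefore a cusp form of weight $\kappa$ for a congruence subgroup. This proves (ii). \qed

\subsection{Non-vanishing}
We finish with examples in which the series is not zero. Suppose that $B$ splits at some real place. Let $T\in B_0$ be positive, and let $\lambda\in F$ be negative exactly at the places of $\Sigma$. Take $V=B^n$ with
\[
\ip{x}{y}=\bar x_1Ty_1+\lambda\sum_{r>1}\bar x_rTy_r .
\]
Then $e=0$ and $M_K$ is compact. We form $Y(T,\phi)$ with $t=1$ and $b=1$.

\begin{prop}\label{nonzero}
For suitable $K$ and $\phi$, the class of $Y(T,\phi)$ in $\overline H{}^{2c}(M_K)$ is nonzero.
\end{prop}

\pf{Proof} Let $P(x)=N(x_1)+\lambda\sum_{r>1}N(x_r)$, and let $H\subset G$ be the unitary group of the hermitian form $P$ on $E^n$. It preserves $P$ on $V$. Let $J_0\in D$ have components $\diag(-T,T,\dots,T)/\sqrt{N(T)}$. The orbit $D'=H(F_\infty)J_0$ is a product of complex balls, of total dimension $c$, and its arithmetic quotients are compact. It is the normal fibre at $J_0$ of $D_{x_0}$, where $x_0=(1,0,\dots,0)$.

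Suppose that $\ip{x}{x}=T$ and that $D_x$ meets $D'$. We move a point of the intersection to $J_0$ by $H(F_\infty)$. Then $\ip{x}{J_0x}=\sqrt{N(T)}$ at each $v\in\Sigma$, that is, $N(x_1)+|\lambda|\sum_{r>1}N(x_r)=1$. So $|P(x)|_v\leq1$. If moreover $P(x)=1$, then $x_r=0$ for $r>1$ and the intersection is transverse. At the other real places $P(x)$ is bounded, because $V$ is definite there.

Let $\phi_0$ be the characteristic function of the closure of a lattice containing $x_0$, and fix a prime $\p$. For an open compact $X\subset F_\p$, put $\phi_X(x)=\phi_0(x)1_X(P(x_\p))$. Note that $P(xu)=P(x)$ for $u\in E^1(\A_f)$. Consider the $x$ that occur in some $Y(T,\phi_X)$ over $D\times K$ and for which $D_x$ meets $D'$. Their values $P(x)$ are bounded and lie in a fixed fractional ideal, so they lie in a finite set $\mathcal P\ni1$. Thus the intersection number of $Y(T,\phi_X)$ with a compact quotient of $D'$ is positive if $X\cap\mathcal P=\{1\}$, and is zero if $X\cap\mathcal P=\emptyset$.

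Suppose now that every $Y(T,\phi)$ is cohomologous to an invariant form. That form is unique, as $M_K$ is compact. Fix the components of $\phi_0$ away from $\p$. The form is then a $G(F_\p)$-invariant linear function of the restriction of $\phi_\p$ to the orbit $\Omega=\{x\in V_\p:\ip{x}{x}=T\}$. So it is a fixed form times $\int_\Omega\phi_\p$.

The function $P$ is not constant on the irreducible variety $\ip{x}{x}=T$, since it takes the values $1$ and $-1$ at a place of $\Sigma$. So it takes infinitely many values near $x_0$ in $\Omega$. We can therefore find sets $X$ of both kinds above for which the integral over $\Omega$ is positive. This is a contradiction. \qed

\begin{thebibliography}{BMM}

\bibitem[An]{An} G. W. Anderson, {\it Theta functions and holomorphic differential forms on compact quotients of bounded symmetric domains}, Duke Math. J. 50 (1983).

\bibitem[BMM]{BMM} N. Bergeron, J. Millson, C. M\oe glin, {\it Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).

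\bibitem[Bo]{Bo} R. Borcherds, {\it The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem[BW]{BW} A. Borel, N. Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[De]{De} P. Deligne, {\it Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem[Fu]{Fu} M. Furusawa, {\it On the theta lift from $\SO_{2n+1}$ to $\widetilde{\Sp}_n$}, J. Reine Angew. Math. 466 (1995).

\bibitem[Ga]{Ga} M. Gaffney, {\it A special Stokes's theorem for complete Riemannian manifolds}, Ann. of Math. 60 (1954).

\bibitem[Gan]{Gan} W. T. Gan, {\it The Saito--Kurokawa space of $\mathrm{PGSp}_4$ and its transfer to inner forms}, in: Eisenstein series and applications, Birkh\"auser, 2008.

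\bibitem[GGI]{GGI} L. Garc\'ia, F. Greer, A. Iribar L\'opez, {\it Symplectic Noether--Lefschetz modularity}, arXiv:2611.37860.

\bibitem[GT]{GT} F. Greer, S. Tayou, {\it Modularity of special cycles on Shimura varieties: a survey}, arXiv:2603.01251.

\bibitem[GKZ]{GKZ} B. Gross, W. Kohnen, D. Zagier, {\it Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).

\bibitem[HZ]{HZ} F. Hirzebruch, D. Zagier, {\it Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976).

\bibitem[Ho]{Ho} R. Howe, {\it Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).

\bibitem[JS]{JS} D. Jiang, D. Soudry, {\it On the genericity of cuspidal automorphic forms of $\SO(2n+1)$, II}, Compos. Math. 143 (2007).

\bibitem[Ku1]{Ku1} S. Kudla, {\it Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

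\bibitem[Ku2]{Ku2} S. Kudla, {\it Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. 86 (1997).

\bibitem[Ku3]{Ku3} S. Kudla, {\it Remarks on generating series for special cycles on orthogonal Shimura varieties}, Algebra Number Theory 15 (2021).

\bibitem[KM1]{KM1} S. Kudla, J. Millson, {\it Tubes, cohomology with growth conditions and an application to the theta correspondence}, Canad. J. Math. 40 (1988).

\bibitem[KM2]{KM2} S. Kudla, J. Millson, {\it Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[Pa]{Pa} R. Parthasarathy, {\it Criteria for the unitarizability of some highest weight modules}, Proc. Indian Acad. Sci. 89 (1980).

\bibitem[PS]{PS} I. Piatetski-Shapiro, {\it On the Saito--Kurokawa lifting}, Invent. Math. 71 (1983).

\bibitem[Pr]{Pr} T. Przebinda, {\it The duality correspondence of infinitesimal characters}, Colloq. Math. 70 (1996).

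\bibitem[Ra]{Ra} S. Rallis, {\it On the Howe duality conjecture}, Compos. Math. 51 (1984).

\bibitem[RY]{RY} E. Rosu, D. Yott, {\it Generating series of a new class of orthogonal Shimura varieties}, Algebra Number Theory 14 (2020).

\bibitem[Sh]{Sh} Y. Shi, {\it Generalized special cycles and theta series}, arXiv preprint.

\end{thebibliography}

\end{document}
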